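# The random-cluster model with $q<1$ is not negatively correlated

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that edges are negatively correlated in every random-cluster measure with $q<1$. We also disprove the Grimmett–Winkler conjecture that edges are negatively correlated in a uniform connected spanning subgraph. Both counterexamples come from one weighted graph on eight vertices and can be checked by hand. It follows that, for small $q$, connection probabilities need not increase with $p$, and a quasi-transitive graph can percolate at one value of $p$ but not at a larger one. A second construction disproves the $8/7$ conjecture of Brändén and Huh and gives positively correlated random-cluster measures on matroids for every $q<1$.

## 1. Introduction

Let $G=(V,E)$ be a finite connected graph with positive edge weights $w_g$. For $q\ge0$, the *random-cluster measure* on sets $\omega\subseteq E$ of open edges is
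$$
\phi(\omega)\ \propto\ q^{k(\omega)-1}w^\omega,\qquad w^\omega=\prod_{g\in\omega}w_g .
$$
Here $k(\omega)$ is the number of components of $(V,\omega)$, and $0^0=1$. When every weight is $p/(1-p)$, we write $\phi_{p,q}$. In particular, $\phi_{1/2,0}$ is the uniform measure on connected spanning subgraphs.

For $q\ge1$ the FKG inequality holds, and much of the theory rests on it. For $q<1$ the conjectured substitute is negative correlation:
$$
\phi(e,f\text{ open})\le\phi(e\text{ open})\,\phi(f\text{ open})\qquad(e\ne f).\tag{NC}
$$

**Conjecture A** (see [GW, §4], [G, §3.9], [P]). (NC) holds on every graph when $0<q<1$.

**Conjecture B** (Grimmett–Winkler [GW, Conjecture 1.1]). (NC) holds for the uniform connected spanning subgraph of every simple graph.

Conjecture A is often stated in the stronger form of negative association, as in [KN]. For spanning trees, (NC) goes back to Kirchhoff.

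### Previous results

Negative correlation is known in the following cases:

- series-parallel graphs (Wagner [W], Semple–Welsh [SW]);
- complete graphs with a common weight at least $1$ (Çiçeksiz–Ravichandran [CR]; Tang–Zhang [TZ1] had treated connected subgraphs of large complete graphs);
- uniform connected subgraphs of complete bipartite graphs (Cao–Fu [CF]);
- certain high-degree regular graphs (Tang–Zhang [TZ2]).

For arbitrary graphs, and indeed matroids, Brändén and Huh proved (NC) up to a factor $2$ using Lorentzian polynomials [BH, Theorem 4.10 and Proposition 2.19]. Tang and Zhang [TZ3] recently sharpened this bound, obtaining the factor $10/9$ for uniform connected subgraphs. Positive correlation was known for non-graphic matroids [SeW, HSW], but Conjectures A and B remained open.

### New results

Let $G_*$ be the complete bipartite graph with parts $\{a_1,a_2,a_3,m\}$ and $\{u,v,r,s\}$, together with the extra edge $f=rs$. Put $e=vm$. Give $e$ and $f$ arbitrary positive weights, and weight the other edges as follows.

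| edge | $ua_i$ | $va_i$ | $um$ | $ra_i,\ sa_i$ | $rm,\ sm$ |
|---|---|---|---|---|---|
| weight | $4t$ | $2t$ | $2t$ | $t$ | $t/100$ |

Throughout, "positively correlated" means that (NC) fails.

**Theorem 1.** If $0<t\le10^{-8}$ and $0\le q\le t^3$, then $e$ and $f$ are positively correlated in the random-cluster measure on $G_*$.

Put $q_0=10^{-24}$. The constants are chosen to keep the estimates short and have not been optimized.

**Theorem 2.** Conjectures A and B are false. More precisely:

1. For every $0\le q\le q_0$ and every $0<p<1$, some finite simple graph has two edges that are positively correlated under $\phi_{p,q}$.
2. Some finite connected subgraph of $\mathbb Z^3$ has two edges that are positively correlated in its uniform connected spanning subgraph.

Complements of connected spanning subgraphs are the independent sets of the cographic matroid. So Theorem 2 also disproves Wagner's conjecture that the independent sets of every regular matroid have the Rayleigh property, and the stronger assertions in [W, Conjecture 5.11].

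Conjecture A would have implied that connection probabilities increase with $p$. This consequence is false too.

**Theorem 3.** Let $0<q\le q_0$. There are $0<p_1<p_2<1$ with the following properties.

1. Some finite simple graph has vertices $r,s$ with $\phi_{p_1,q}(r\leftrightarrow s)>\phi_{p_2,q}(r\leftrightarrow s)$.
2. On some connected, locally finite, quasi-transitive graph, the free random-cluster measure has an infinite cluster almost surely at $p_1$, and almost surely has none at $p_2$.

Our last result concerns matroids. Let $B_{xy}$ count the bases that contain the element $i$ exactly $x$ times and the element $j$ exactly $y$ times, where $x,y\in\{0,1\}$. Huh, Schröter and Wang [HSW] showed that the supremum of $B_{00}B_{11}/(B_{10}B_{01})$ over all matroids lies between $8/7$ and $2$. Brändén and Huh conjectured that every basis generating polynomial is $8/7$-Rayleigh [BH, Conjecture 3.12], which would make the lower bound sharp.

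**Theorem 4.**

1. There are real-representable matroids for which $B_{00}B_{11}/(B_{10}B_{01})$ is arbitrarily close to $4/3$. In particular, the $8/7$ conjecture is false.
2. For every $0<q<1$, some real-representable matroid has two positively correlated elements in a random-cluster measure $\phi(S)\propto q^{-\operatorname{rk}(S)}w^S$.

We do not settle Kahn's conjecture [K] that (NC) holds for uniform *forests*, which is the other half of [GW, Conjecture 1.1]. Nor do we decide (NC) for planar graphs, or for graphs with $q$ close to $1$.

### The idea

The vertices $r$ and $s$ are twins. By symmetry, $e$ and $f$ are exactly independent in the weighted spanning tree. Near the spanning-tree limit, the sign of their correlation is therefore decided by a correction term. For forests, Çiçeksiz and Ravichandran [CR] proved that the corresponding correction is a sum of squares.

For connected subgraphs, we express the correction through the second moment of the tree masses in a random rooted forest on $G_*-\{r,s\}$. Negative correlation would force that moment to increase when an edge is opened. We show that it can decrease.

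## 2. Summing out twin vertices

Let $H$ be a finite weighted graph. Form $G$ by adding vertices $r,s$, the edge $f=rs$, and, for each $z\in V(H)$, edges $rz$ and $sz$ of the same weight $x_z\ge0$. An edge of weight zero is absent.

For $A\subseteq E(H)$, let $C$ range over the components of $(V(H),A)$, and put
$$
y_C=\prod_{z\in C}(1+x_z)-1,
$$
$$
W(A)=w^A\prod_C\,(q+2y_C+y_C^2),\qquad
R(A)=\prod_{C:\,y_C>0}\frac{q+2y_C}{q+2y_C+y_C^2}.
$$
Let $\nu$ be the probability measure proportional to $W$.

**Lemma 5.** If $\mathcal B$ is an event determined by the edges of $H$, and $\nu(\mathcal B)>0$, then
$$
\frac{\phi(f\text{ closed},\ \mathcal B)}{\phi(f\text{ open},\ \mathcal B)}
=\frac{1-(1-q)\,\mathbb E_\nu[R\mid\mathcal B]}{w_f}.
$$

*Proof.* Fix the set $A$ of open edges of $H$, and sum over the edges between each component $C$ and $\{r,s\}$. If none is open, $C$ remains a separate cluster and contributes $q$. Joining $C$ to $r$ only, to $s$ only, or to both contributes $y_C$, $y_C$, or $y_C^2$, respectively.

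With $f$ open, the total weight is therefore $w_fW(A)$. With $f$ closed, there is one additional cluster exactly when no component is joined to both twins. The total weight is then
$$
W(A)-(1-q)\,w^A\prod_C(q+2y_C)=W(A)\bigl(1-(1-q)R(A)\bigr).
$$
Now sum over $A\in\mathcal B$. ∎

Consequently, for $q<1$, an edge $e$ of $H$ is positively correlated with $f$ if
$$
\mathbb E_\nu[R\mid e\text{ open}]>\mathbb E_\nu[R\mid e\text{ closed}].\tag{1}
$$

## 3. Opening an edge can make trees smaller

From now on, $H=G_*-\{r,s\}$. This is the complete bipartite graph with parts $\{a_1,a_2,a_3,m\}$ and $\{u,v\}$. Give it conductances and vertex masses
$$
c_{ua_i}=2,\qquad c_{va_i}=c_{um}=c_e=1,
$$
$$
\eta_{a_i}=1,\qquad \eta_m=\delta>0,\qquad \eta_u=\eta_v=0 .
$$
Write $\eta(C)$ for the total mass of $C$. Consider the usual random rooted forest measure
$$
\mu(F)\ \propto\ c^F\prod_C\eta(C)
$$
on spanning forests of $H$. For any edge set $A$, define
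$$
X(A)=\sum_C\eta(C)^2 .
$$

**Lemma 6.**
$$
\mathbb E_\mu[X\mid e\text{ closed}]-\mathbb E_\mu[X\mid e\text{ open}]
=\frac{\delta\,(3-216\delta-98\delta^2)}{(2+3\delta)(27+16\delta)}.
$$
For $\delta=1/100$, this exceeds $1.5\cdot10^{-4}$.

*Proof.* Only forests in which every tree meets $\{a_1,a_2,a_3,m\}$ have positive weight. We classify them by the partition they induce on this set, up to permutations of the $a_i$. For example, type $12|3m$ means that two of the $a_i$ share a tree and the third shares a different tree with $m$.

Write $X=3+\delta^2+2S$, where $S$ is the sum of $\eta_z\eta_{z'}$ over unordered pairs of distinct vertices in the same tree. The last four columns below give $\sum c^F$ for each type, according to which of $um$ and $e$ are open.

| type | $\prod\eta(C)$ | $S$ | neither | $um$ only | $e$ only | both |
|---|---|---|---|---|---|---|
| $1\vert2\vert3\vert m$ | $\delta$ | $0$ | 18 | 3 | 6 | 1 |
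| $12\vert3\vert m$ | $2\delta$ | $1$ | 54 | 3 | 12 | 0 |
| $123\vert m$ | $3\delta$ | $3$ | 54 | 1 | 8 | 0 |
| $1m\vert2\vert3$ | $1+\delta$ | $\delta$ | 0 | 18 | 18 | 9 |
| $12m\vert3$ | $2+\delta$ | $1+2\delta$ | 0 | 48 | 42 | 27 |
| $12\vert3m$ | $2+2\delta$ | $1+\delta$ | 0 | 6 | 12 | 0 |
| $123m$ | $3+\delta$ | $3+3\delta$ | 0 | 54 | 54 | 27 |

To derive the table, consider two hubs, joined to each $a_i$ with conductances $\alpha$ and $\beta$ respectively, where $\{\alpha,\beta\}=\{1,2\}$. The forests of this $K_{2,3}$ in which neither hub is isolated fall into three classes.

- Those with two edges leave the $a_i$ separate. Their weight is $9\alpha\beta=18$.
- Those with three edges join exactly two of the $a_i$. Their weight is $9\alpha\beta(\alpha+\beta)=54$. Of this, $3\alpha\beta^2$ comes from forests in which the $\alpha$-hub is attached to the remaining $a_i$.
- Those with four edges are spanning trees. Their weight is $3\alpha\beta(\alpha+\beta)^2=54$.

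If neither $um$ nor $e$ is open, then $m$ is isolated. This gives the column "neither".

If exactly one is open, let the $\alpha$-hub be the hub joined to $m$. When that hub has another open edge, the list above gives the last four rows. When it has none, the other hub is joined to one, two or three of the $a_i$. The respective weights are $3\beta$, $3\beta^2$ and $\beta^3$, which give the first three rows.

If both are open, then $u,m,v$ act as a single hub joined to each $a_i$ with conductance $3$. This gives the weights $1,9,27,27$ in the last column.

Let $Z_0$ and $Z_1$ be the sums of $c^F\prod\eta(C)$ with $e$ closed and open, respectively. Let $N_0$ and $N_1$ be the same sums with the extra factor $S$. The table gives
$$
\begin{aligned}
Z_0&=288+432\delta, & N_0&=594+1539\delta+288\delta^2,\\
Z_1&=432+256\delta, & N_1&=891+1488\delta+432\delta^2 .
\end{aligned}
$$
Hence
$$
N_0Z_1-N_1Z_0=1152\,\delta\,(3-216\delta-98\delta^2),\qquad
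Z_0Z_1=2304\,(2+3\delta)(27+16\delta).
$$
The difference in the lemma is $2(N_0/Z_0-N_1/Z_1)$, which proves the formula. At $\delta=1/100$ it equals $0.008302/55.1348>1.5\cdot10^{-4}$. ∎

The mechanism is as follows. The hubs $u$ and $v$ have proportional conductances, so at $\delta=0$ linking them does not change the law of the partition of the $a_i$. For small $\delta>0$, the edge $e$ acts as a switch that moves the mass at $m$ from $u$ towards $v$. There it is more likely to join the smaller tree: the odds of $12|3m$ against $12m|3$ rise from $6:48$ to $12:69$.

## 4. Proof of Theorem 1

Take $\delta=1/100$. The conditional laws given the state of $e$ do not depend on $w_e$, so we may assume $w_e=2t$. Then $G_*$ is the graph of Section 2 with
$$
w_g=2t\,c_g\quad(g\in E(H)),\qquad x_z=t\,\eta_z .
$$
We verify (1) by comparing $R$ with $X$, and $\nu$ with $\mu$. Note that always $3\le X\le3.01^2<9.1$.

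**Step 1: comparing $R$ with $X$.** For $y>0$,
$$
0\le\frac{q+2y}{q+2y+y^2}-\frac2{2+y}
=\frac{qy^2}{(q+2y+y^2)(2y+y^2)}\le\frac q4 .
$$
At most four components have $y_C>0$, and all the factors lie in $[0,1]$. So $R$ differs from $\prod_C2/(2+y_C)$ by at most $q$.

Put $\xi_C=\log(1+y_C)$ and $\Lambda=\prod_z(1+t\eta_z)$. The number $\Lambda$ does not depend on $A$, and
$$
\Lambda^{1/2}\prod_C\frac2{2+y_C}=\prod_C\frac1{\cosh(\xi_C/2)} .
$$
Let $\sigma=\frac18\sum_C\xi_C^2$. The inequalities
$$
1-\frac{x^2}2\le\frac1{\cosh x}\le\frac1{1+x^2/2}
$$
show that the last product lies between $1-\sigma$ and $1/(1+\sigma)\le1-\sigma+\sigma^2$.

Since each $\eta_z\le1$, we have $t\eta(C)(1-t/2)\le\xi_C\le t\eta(C)$. Therefore $(1-t)\,t^2X/8\le\sigma\le t^2X/8$. Using $q\le t^3$, we obtain for every $A$
$$
\left|\Lambda^{1/2}R-1+\frac{t^2}8X\right|
\le\Lambda^{1/2}q+\frac{t^3X}8+\sigma^2\le3t^3 .\tag{2}
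$$

**Step 2: comparing $\nu$ with $\mu$.** Put
$$
\tilde\eta(C)=\frac{q+2y_C+y_C^2}{2t}.
$$
We have $2t\eta(C)\le(1+y_C)^2-1\le\exp(2t\eta(C))-1$ and $\eta(C)\le3.01$. Hence
$$
\eta(C)\le\tilde\eta(C)\le\eta(C)+10t .
$$
Let $\gamma(A)=|A|+k(A)-6$. This is a nonnegative integer, and it vanishes exactly when $A$ is a forest. The measures $\nu$ and $\mu$ are proportional, respectively, to
$$
U(A)=(2t)^{-6}W(A)=(2t)^{\gamma(A)}c^A\prod_C\tilde\eta(C),
\qquad
U_0(A)=\mathbf 1_{\{\gamma(A)=0\}}\,c^A\prod_C\eta(C).
$$
There are at most six components, and $\prod_C\max\{1,\tilde\eta(C)\}\le3.1$. For a forest, changing one factor at a time gives $U-U_0\le6\cdot10t\cdot3.1\,c^A$. For any other $A$, we have $U\le2t\cdot3.1\,c^A$. In both cases,
$$
0\le U(A)-U_0(A)\le190\,t\,c^A .
$$

Fix either state of $e$. Over the sets $A$ with that state,
$$
\sum c^A=3^3\cdot2^4=432,\qquad \sum U_0(A)\ge\min(Z_0,Z_1)\ge288 .
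$$
The conditional laws under $\nu$ and $\mu$ are therefore within total variation distance $432\cdot190\,t/288=285t$. Since $X$ lies in an interval of length $6.1$,
$$
\bigl|\mathbb E_\nu[X\mid\text{state of }e]-\mathbb E_\mu[X\mid\text{state of }e]\bigr|\le1800\,t .\tag{3}
$$

**Step 3: conclusion.** Combining (2), (3) and Lemma 6 gives
$$
\begin{aligned}
\Lambda^{1/2}\bigl(\mathbb E_\nu[R\mid e\text{ open}]-\mathbb E_\nu[R\mid e\text{ closed}]\bigr)
&\ge\frac{t^2}8\bigl(1.5\cdot10^{-4}-3600\,t\bigr)-6t^3\\
&=\frac{t^2}8\bigl(1.5\cdot10^{-4}-3648\,t\bigr).
\end{aligned}
$$
This is positive for $t\le10^{-8}$, so (1) holds. ∎

## 5. Equal weights and non-monotonicity

We use the standard series and parallel reductions (see [So]). Replace an edge by a path of $\ell$ edges of weight $\beta$, and call the path open when all its edges are open. If $n\ge1$ of its edges are closed, it contains $n-1$ internal clusters. The path therefore acts exactly as one edge of weight
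$$
\sigma_\ell(\beta)=\Biggl(\sum_{n=1}^{\ell}\binom\ell n\beta^{-n}q^{n-1}\Biggr)^{-1}
=\begin{cases}\dfrac{q}{(1+q/\beta)^\ell-1},&q>0,\\[2ex]\beta/\ell,&q=0.\end{cases}
$$
Likewise, $N$ such paths in parallel act as one edge of weight
$$
\bigl(1+\sigma_\ell(\beta)\bigr)^N-1 .\tag{4}
$$

### Proof of Theorem 2

**Part 1.** Let $\beta=p/(1-p)$, and take $G_*$ with $t=10^{-8}$ and $w_e=w_f=\beta$. Since $\sigma_\ell(\beta)\to0$ as $\ell\to\infty$, the numbers (4) with $\ell\ge2$ are dense in $(0,\infty)$.

Replace each edge other than $e$ and $f$ by a network of parallel paths whose effective weight approximates the required weight. Use identical networks for equal weights. The resulting graph is simple. The strict inequality in Theorem 1 persists by continuity when the approximations are close enough.

**Part 2.** Now $q=0$ and $\beta=1$, so a path of length $\ell$ has effective weight $1/\ell$. Let $L\ge2.5\cdot10^7$ be an integer, and subdivide $G_*$ with the following path lengths.

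| edge | $ua_i$ | $va_i$ | $um$ | $ra_i,\ sa_i$ | $rm,\ sm$ |
|---|---|---|---|---|---|
| length | $L$ | $2L$ | $2L$ | $4L$ | $400L$ |

The effective weights are exactly those of Theorem 1 with $t=1/(4L)$. This is already an explicit simple graph violating Conjecture B.

We may also subdivide $e$ and $f$, and mark one edge on each of the two resulting paths. To see this, record the total weights of the four joint states of the marked edges in a $2\times2$ matrix. Positive correlation means that its determinant is positive. Subdividing a marked edge multiplies this matrix, on one side, by a triangular matrix with positive diagonal, because a closed marked edge forces its path to be closed. The sign of the determinant is unchanged.

Finally, $G_*$ has maximum degree five, so a subdivision of it embeds in $\mathbb Z^3$. Place its eight vertices far apart at points with even coordinate sum, and join them by internally disjoint lattice paths. These paths have even length. Route each one so that it takes a step in a common horizontal plane, with no part of the drawing above that plane.

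Replacing such a step by a detour that goes up, across and down lengthens its path by any chosen even amount. Different detours are disjoint. For all sufficiently large even $L$, we can therefore realize the lengths in the table. ∎

### Proof of Theorem 3

**Part 1.** Take the graph from Theorem 2(1) with $p=1/2$, and delete $f$. Give the remaining edges a common weight $\beta$. Let $\tau_0(\beta)$ and $\tau_1(\beta)$ be the probabilities of $r\leftrightarrow s$, conditional on $e$ being closed and open, respectively.

If $f$ is restored, the corresponding conditional odds that it is open are
$$
w_f\bigl(\tau_x+q^{-1}(1-\tau_x)\bigr),\qquad x=0,1 .
$$
This expression is decreasing in $\tau_x$, so positive correlation gives $\tau_1(1)<\tau_0(1)$. By continuity, there are $\beta_1<\beta_2$ near $1$ with $\tau_1(\beta_2)<\tau_0(\beta_1)$. Put $p_n=\beta_n/(1+\beta_n)$ for $n=1,2$.

Choose $\rho$ with
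$$
1+q/\beta_2<\rho<1+q/\beta_1 .
$$
Replace $e$ by $\lfloor\rho^\ell\rfloor$ parallel paths of length $\ell$. By (4), as $\ell\to\infty$, their effective weight tends to $0$ at $\beta_1$ and to $\infty$ at $\beta_2$. The two connection probabilities tend to $\tau_0(\beta_1)$ and $\tau_1(\beta_2)$. For large $\ell$, we obtain a finite simple graph $K$ on which
$$
\theta_1:=\phi_{p_1,q}(r\leftrightarrow s)\ >\ \phi_{p_2,q}(r\leftrightarrow s)=:\theta_2 .
$$

**Part 2.** Since $0<\theta_2<\theta_1<1$, there are positive integers $n$ and $d$ with $\theta_1^{-n}<d<\theta_2^{-n}$. Replace each edge of the $(d+1)$-regular tree by a chain of $n$ copies of $K$, glued at their terminals $r,s$. The graph $K$ has an automorphism exchanging its terminals, so the resulting locally finite graph is quasi-transitive.

Random-cluster measures factor at cut vertices. Thus the free infinite-volume measure exists, and the copies of $K$ are independent under it. Infinite clusters correspond to those of Bernoulli percolation on the tree, with parameter $\theta_1^n$ at $p_1$ and $\theta_2^n$ at $p_2$. The critical value on the tree is $1/d$, and $\theta_2^n<1/d<\theta_1^n$. ∎

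## 6. Matroids: proof of Theorem 4

The construction is in the spirit of the examples in [HSW]: one marked element lies on several flats, and the other is free. We use just two flats, but of large rank.

Let $L_1,L_2\subset\mathbb R^{2N-1}$ be $N$-dimensional subspaces meeting in a line, and let the vector $i$ span that line. Choose a set $E_1$ of $2N$ generic vectors in $L_1$, a set $E_2$ of $2N$ generic vectors in $L_2$, and a generic vector $j$ in the whole space. For $1\le h<N$, truncate the resulting matroid to rank $2N-h$. A generic projection shows that the truncation is real-representable.

Suppose a set contains $k_1$ elements of $E_1$ and $k_2$ elements of $E_2$. Let $x,y\in\{0,1\}$ indicate whether it contains $i$ and $j$. Its rank is
$$
\min\bigl\{\min(k_1,N-x)+\min(k_2,N-x)+x+y,\ \ 2N-h\bigr\}.\tag{5}
$$
Write $b_k=\binom{2N}k$.

**Part 1.** Take $h=1$. By (5),
$$
\begin{aligned}
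B_{00}&=2b_Nb_{N-1}, & B_{10}&=b_{N-1}^2,\\
B_{11}&=2b_{N-1}b_{N-2}, & B_{01}&=b_{N-1}^2+2b_Nb_{N-2}.
\end{aligned}
$$
Therefore
$$
\frac{B_{00}B_{11}}{B_{10}B_{01}}=\frac{4\kappa}{1+2\kappa},
\qquad
\kappa=\frac{b_Nb_{N-2}}{b_{N-1}^2}=\frac{N^2-1}{N^2+2N}.
$$
The ratio tends to $4/3$. Already for $N=5$, a matroid of rank $9$ on $22$ elements, it equals $96/83>8/7$.

For the basis generating polynomial $P$, this ratio is $P\,\partial_i\partial_jP/(\partial_iP\,\partial_jP)$, evaluated at $w_i=w_j=0$ with all other variables equal to $1$. So $P$ is not $8/7$-Rayleigh.

**Part 2.** Give $i$ and $j$ weight $1$, and all other elements weight $w=\sqrt q$. Let $Z_{xy}$ be the total weight of the sets with indicators $x,y$.

Put $z_a=k_a-N+x$ for $a=1,2$, and write $z^\pm=\max(\pm z,0)$. With $n=h-x+y$, formula (5) gives
$$
w^{k_1+k_2}q^{-\operatorname{rk}}
=w^{h-2N-x-y}\;w^{\,z_1^++z_2^++|n-z_1^--z_2^-|}.
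$$
The last factor is summable over $\mathbb Z^2$. The ratio $b_{N-x+z}/b_N$ is at most $1$, and tends to $1$ for fixed $z$. By dominated convergence, as $N\to\infty$ with $h$ fixed,
$$
\frac{Z_{00}Z_{11}}{Z_{10}Z_{01}}\longrightarrow\frac{g(h)^2}{g(h-1)\,g(h+1)},
\qquad
g(n)=\sum_{z\in\mathbb Z^2}w^{\,z_1^++z_2^++|n-z_1^--z_2^-|}.
$$
Put $\lambda=1/(1-w)$, and group the terms by $k=z_1^-+z_2^-$. For $n\ge0$,
$$
g(n)=\lambda^2w^n+\sum_{k\ge1}(k-1+2\lambda)\,w^{|n-k|}
=\frac{1+w}{1-w}\,(n-1+2\lambda)+O(w^n).
$$
It follows that
$$
g(h)^2-g(h-1)\,g(h+1)\longrightarrow\Bigl(\frac{1+w}{1-w}\Bigr)^2>0\qquad(h\to\infty).
$$
Choose $h$ large and then $N$ large. Then $Z_{00}Z_{11}>Z_{10}Z_{01}$, so $i$ and $j$ are positively correlated. ∎

## References

[BH] P. Brändén and J. Huh, *Lorentzian polynomials*, Ann. of Math. 192 (2020), 821–891.

[CF] Y. Cao and H. Fu, *Negative edge correlation in complete bipartite graphs*, arXiv:2610.36749.

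[CR] R. A. Çiçeksiz and M. Ravichandran, *Negative correlations for forests and the $q<1$ random cluster model*, arXiv:2610.00549.

[G] G. R. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[GW] G. R. Grimmett and S. N. Winkler, *Negative association in uniform forests and connected graphs*, Random Structures Algorithms 24 (2004), 444–460.

[HSW] J. Huh, B. Schröter and B. Wang, *Correlation bounds for fields and matroids*, J. Eur. Math. Soc. 24 (2022), 1335–1351.

[K] J. Kahn, *A normal law for matchings*, Combinatorica 20 (2000), 339–391.

[KN] J. Kahn and M. Neiman, *Negative correlation and log-concavity*, arXiv:0712.3507.

[P] R. Pemantle, *Towards a theory of negative dependence*, J. Math. Phys. 41 (2000), 1371–1390.

[SeW] P. D. Seymour and D. J. A. Welsh, *Combinatorial applications of an inequality from statistical mechanics*, Math. Proc. Cambridge Philos. Soc. 77 (1975), 485–495.

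[So] A. D. Sokal, *The multivariate Tutte polynomial (alias Potts model) for graphs and matroids*, arXiv:math/0503607.

[SW] C. Semple and D. Welsh, *Negative correlation in graphs and matroids*, Combin. Probab. Comput. 17 (2008), 423–435.

[TZ1] P. Tang and Z. Zhang, *Pairwise negative correlation for uniform spanning subgraphs of the complete graph*, arXiv:2603.10738.

[TZ2] P. Tang and Z. Zhang, *Negative correlation for the random-cluster model below one on high-degree regular graphs*, arXiv:2609.11578.

[TZ3] P. Tang and Z. Zhang, *Pairwise correlation bounds for the random-cluster model with cluster weight at most one*, arXiv:2611.11993.

[W] D. G. Wagner, *Negatively correlated random variables and Mason's conjecture*, arXiv:math/0602648.
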